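\documentclass{amsart}

\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{\mathsf{area}}
\DeclareMathOperator{\rank}{\mathsf{rank}}
\DeclareMathOperator{\degr}{\mathsf{deg}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Hone}{\mathsf{H}_1}
\newcommand{\Hltwo}{\mathsf{H}_1^{(2)}}
\newcommand{\bltwo}{b_1^{(2)}}

\begin{document}

\title[Hierarchies and $2$-Torsion]{Hierarchical Accessibility for Groups with $2$-Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely presented group whose finite subgroups have bounded order has a finite hierarchy over any elementary family of subgroups. This extends work of Delzant--Potyagailo and Louder--Touikan, which excludes infinite dihedral groups. The extension replaces their count of triangles by a Gauss--Bonnet count of right-angled polygons, and uses $\ell^2$-Betti numbers to detect the splittings that this count misses. We also prove that every relatively hyperbolic group has a finite hierarchy over its elementary subgroups, with no assumption on torsion.
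\end{abstract}

\maketitle

\section{Introduction}

Let $\cC$ be a family of subgroups of a group $G$, closed under conjugation and under passing to subgroups. A subgroup \emph{splits over $\cC$} if it acts on a tree with edge stabilizers in $\cC$ and with no fixed vertex. A \emph{hierarchy over $\cC$} is obtained by letting $G$ act cocompactly on a tree with edge stabilizers in $\cC$, doing the same for the stabilizer of one vertex in each orbit, and so on. The groups at which one stops are \emph{terminal}. The group $G$ is \emph{strongly accessible over $\cC$} if it has a finite hierarchy in which each terminal group belongs to $\cC$ or does not split over $\cC$.

The size of a single splitting is bounded by theorems of Linnell~\cite{Li83}, Dunwoody~\cite{Du85}, and Bestvina and Feighn~\cite{BF91}. Hierarchies are harder to control, because an edge group of one splitting need not fix a vertex in the next. Delzant and Potyagailo stated that finitely presented groups are strongly accessible over elementary families~\cite[Thm 3.2]{DP01}. Louder and Touikan found an error in the proof, and established the statement under two further hypotheses: ascending chains of finite subgroups of members of $\cC$ stabilize, and no two-ended subgroup maps onto the infinite dihedral group~\cite[Thm 2.9]{LT17}. They also treat relatively hyperbolic groups with no noncentral element of order two, and hyperbolic groups that are virtually without $2$-torsion~\cite[Cor 2.7]{LT17}. For the hyperbolic case see also~\cite{Va08, Hi21}.

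These arguments count the triangles of a $2$-complex, and they send a vertex whose stabilizer fixes no point of the tree to a fixed end. An infinite dihedral group may have no fixed end. The remedy in~\cite{LT17, Hi21} is to pass to a subgroup of finite index without $2$-torsion, but such a subgroup need not exist. A parabolic subgroup can be an infinite simple group containing an involution, and residual finiteness cannot be assumed even for hyperbolic groups~\cite{OA26}.

In this paper we remove the restriction on dihedral groups. The plan is taken from Mart\'inez-Pedroza and Wise~\cite{MW13}, whose work on coherence also had to do without a torsion-free subgroup of finite index. They combine a combinatorial Gauss--Bonnet formula, the monotonicity of the first $\ell^2$-Betti number under equivariant $\pi_1$-surjections, and the stabilization of a sequence of equivariant immersions. We use the same three ingredients. In addition, tracks are due to Dunwoody~\cite{Du85}, the use of von Neumann dimension for accessibility goes back to Linnell~\cite{Li83}, and comparing the number of corners of a polygon with four is familiar from boundary patterns in Haken manifolds~\cite{Jo79}.

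\begin{defn}[Elementary Family]
A family $\cC$ as above is \emph{elementary} if it contains all finite subgroups of $G$ and:
\begin{enumerate}
\item each infinite member lies in a unique maximal member, which is its own normalizer, and
\item no member contains a nonabelian free group.
\end{enumerate}
\end{defn}

This is the notion of~\cite{DP01}, except that we include all finite subgroups and omit an axiom about ascending unions of finite groups. That axiom is vacuous in the following theorem.

\begin{thm}[Strong accessibility]\label{thm:main}
Let $G$ be a finitely presented group whose finite subgroups have bounded order. Then $G$ is strongly accessible over every elementary family.
\end{thm}

The proof runs as follows. Each group in the hierarchy acts on a polygonal complex whose vertices stand for points, lines, and segments meeting at right angles. Such a complex maps to a tree without any choice of ends, so dihedral groups play no special role. Cutting along tracks gives complexes for the vertex groups. By a Gauss--Bonnet count, the area does not increase. When the area is preserved, each track can be pushed onto the $1$-skeleton. If some pushed track carries an $\ell^2$-cycle, then collapsing the tracks lowers the first $\ell^2$-Betti number of the $1$-skeleton. If none does, then the vertex group acts on a complex immersed in the original one, in which fewer polygons meet along some edge. Thus one of three numbers drops at each step, and the values that they take are well ordered.

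\begin{cor}[Subgroups of hyperbolic groups]
Every finitely presented subgroup of a hyperbolic group is strongly accessible over its virtually cyclic subgroups.
\end{cor}
\begin{proof}
In a hyperbolic group, finite subgroups have bounded order, and each infinite virtually cyclic subgroup lies in a unique maximal one, which is almost malnormal. These properties pass to subgroups, so Theorem~\ref{thm:main} applies.
\end{proof}

Such subgroups need not be hyperbolic~\cite{Br99}. Our second result allows arbitrary parabolic subgroups and arbitrary torsion. A subgroup of a relatively hyperbolic group is \emph{elementary} if it is virtually cyclic or parabolic. An action on a tree is \emph{admissible} if its edge stabilizers are elementary and each elementary subgroup is virtually cyclic or fixes a vertex.

\begin{thm}[Relatively hyperbolic groups]\label{thm:relhyp}
Let $G$ be finitely generated and hyperbolic relative to finitely many infinite subgroups. Then $G$ has a finite hierarchy of admissible actions, in which each terminal group is elementary or fixes a vertex in every admissible action.
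\end{thm}

In the next statement, a \emph{tree} has edge stabilizers in $\cC$ in the setting of Theorem~\ref{thm:main}, and is admissible in the setting of Theorem~\ref{thm:relhyp}. A non-elementary subgroup is \emph{rigid} if it fixes a vertex in every tree on which it acts. The chains in the second part include those obtained by repeatedly passing to a universally elliptic vertex group of a JSJ decomposition~\cite{GL17}.

\begin{cor}[Iterated JSJ decompositions]
Let $G$ be as in Theorem~\ref{thm:main} or Theorem~\ref{thm:relhyp}.
\begin{enumerate}
\item There are finitely many rigid subgroups such that every rigid subgroup is conjugate into one of them.
\item There is a bound on the length of strictly descending chains $G=K_0>\dots>K_n$ of non-elementary subgroups in which $K_{i+1}$ is a vertex stabilizer of some $K_i$-tree and fixes a vertex in every $K_i$-tree.
\end{enumerate}
\end{cor}
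\begin{proof}
Take a hierarchy given by the theorem, of height $h$. A rigid subgroup fixes a vertex at each level, so it is conjugate into a terminal group. That group is non-elementary and hence rigid.

Suppose a chain has $n>h$. If $K_i$ lies in a conjugate of a non-terminal group of the hierarchy, then $K_{i+1}$ lies in a conjugate of a group one level further down. So $K_h$ lies in a rigid subgroup $R$. Suppose $R\leq K_i$ with $i\leq h$. Then $R$ fixes a vertex of the tree that defines $K_{i+1}$. The non-elementary group $K_n\leq R\cap K_{i+1}$ fixes no edge, so this vertex has stabilizer $K_{i+1}$, and $R\leq K_{i+1}$. By induction $K_h\leq R\leq K_{h+1}$, a contradiction.
\end{proof}

We do not remove every hypothesis. Theorem~\ref{thm:main} requires a bound on the orders of finite subgroups, where~\cite{LT17} requires only a chain condition. We also do not treat slender splittings of groups without an elementary family. The full statement of Delzant and Potyagailo is not settled here.

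\begin{conjecture}
Theorem~\ref{thm:main} holds with no bound on finite subgroups, provided that $\cC$ contains all ascending unions of finite subgroups.
\end{conjecture}

\subsection*{Outline of the paper.}
Section~\ref{sec:prelim} sets up a framework covering both theorems and collects facts about $\ell^2$-Betti numbers. Section~\ref{sec:junction} defines junction complexes and their complexity, and Section~\ref{sec:folding} simplifies them by equivariant folding. Section~\ref{sec:gb} contains the Gauss--Bonnet count. Section~\ref{sec:preserve} treats the splittings that preserve area. The theorems are proved in Section~\ref{sec:hierarchies}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Complexes and trees}

Complexes have dimension at most two, and $2$-cells are attached along closed edge paths. Actions are cellular and without inversions. The $H$-stabilizer of a cell $\sigma$ is $H_\sigma$, and $|H_\sigma|^{-1}$ means zero when $H_\sigma$ is infinite. An action is \emph{cocompact} if it has finitely many orbits of cells. Homology $\Hone$ has complex coefficients. A subgroup acting on a tree is \emph{elliptic} if it fixes a vertex. Finite groups count as virtually cyclic.

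The \emph{girth} of a graph is the length of a shortest embedded cycle. If the girth is at least five, then closed paths of length at most four are null-homotopic, and vertices at distance at most two are joined by a unique geodesic. A \emph{fold} is the quotient of a graph by an equivalence relation on edges under which equivalent edges issue from a common vertex. Folds are $\pi_1$-surjective~\cite{St83}, and so are the maps that collapse disjoint connected subcomplexes to points.

\subsection{Peripheral structures}

\begin{defn}[Peripheral Structure]\label{defn:peripheral}
A \emph{peripheral structure} on $G$ with constant $M$ is a conjugation-invariant set $\cP$ of infinite subgroups such that:
\begin{enumerate}
\item each member of $\cP$ is its own normalizer,
\item distinct members intersect in at most $M$ elements, and
\item each finite subgroup of order greater than $M$ lies in a member.
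\end{enumerate}
A subgroup is \emph{elementary} if it is finite or lies in a member of $\cP$. An action of $H\leq G$ on a tree is \emph{admissible} if edge stabilizers are elementary and each elementary subgroup of $H$ is elliptic or virtually cyclic.
\end{defn}

An elementary subgroup of order greater than $M$ lies in a unique member of $\cP$. In the setting of Theorem~\ref{thm:main}, the maximal infinite members of $\cC$ form a peripheral structure whose elementary subgroups are the members of $\cC$. The next lemma uses the tree of cylinders of Guirardel and Levitt~\cite{GL11}.

\begin{lem}[Admissible Trees]\label{lem:cylinders}
In the setting of Theorem~\ref{thm:main}, suppose that $H\notin\cC$ splits over $\cC$. Then $H$ has an admissible action with no fixed vertex.
\end{lem}
\begin{proof}
Let $H$ act on $T$ with edge stabilizers in $\cC$ and no fixed vertex. For $P\in\cP$, let $T_P$ be the union of the edges whose stabilizer is an infinite subgroup of $P$. As $H\cap P$ has no nonabelian free subgroup, it fixes a vertex, fixes an end, or preserves a line. If $e\subseteq T_P$, then a subgroup of index at most two in $H_e$ fixes pointwise the convex hull of $e$ and that vertex, end, or line. This hull therefore lies in $T_P$, so $T_P$ is connected.

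Replace the edges of each nonempty $T_P$ by a cone on its vertex set. Since distinct $T_P$ have no common edge, the result is a tree. The cone point of $T_P$ has stabilizer $H\cap P$. So edge stabilizers are elementary and $H$ fixes no vertex.

If $T_P$ is empty, then $H\cap P$ acts on $T$ with finite edge stabilizers. If it preserves a line, it is virtually cyclic. If it fixes an end, then the kernel of its translation homomorphism to $\mathbb Z$ is an ascending union of finite groups, hence finite. In every case $H\cap P$ is elliptic in the new tree or virtually cyclic.
\end{proof}

\subsection{$\ell^2$-Betti numbers}

Let $\cN H$ be the von Neumann algebra of $H$. For an $H$-complex $Z$ put
\[ \Hltwo(H,Z)=\Hone\bigl(\cN H\otimes_{\C H}C_*(Z;\C)\bigr), \qquad \bltwo(H,Z)=\dim_{\cN H}\Hltwo(H,Z).\]
We use the following facts from~\cite[Ch.~6]{Lu02}. Dimension is additive on short exact sequences. A nonzero submodule of a finitely generated projective module has positive dimension. For $K\leq H$ we have $\bltwo(H,H\times_K Z)=\bltwo(K,Z)$. Finally, for a connected cocompact $H$-graph $\Gamma$,
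\begin{equation}\label{eq:euler}
\bltwo(H,\Gamma)=|H|^{-1}+\sum_{\varepsilon}|H_\varepsilon|^{-1}-\sum_{y}|H_y|^{-1},
\end{equation}
where the sums run over orbits of edges and of vertices.

Part~\eqref{c:surj} of the next lemma is~\cite[Cor 5.5]{MW13}, with no hypothesis on stabilizers.

\begin{lem}[Comparison]\label{lem:compare}
Let $Z$ and $Z'$ be $H$-complexes.
\begin{enumerate}
\item\label{c:surj} If $Z$ and $Z'$ are connected and a cellular $H$-map $Z\to Z'$ is surjective on $\Hone$, then it is surjective on $\Hltwo$.
\item\label{c:collapse} Suppose $Z'$ is obtained by collapsing each component of an invariant subcomplex $A\subseteq Z$ to a point. Then $\Hltwo(H,Z')$ is the quotient of $\Hltwo(H,Z)$ by the image of $\Hltwo(H,A)$.
\item\label{c:glue} Suppose $Z'$ is obtained from $Z$ by identifying vertices, and $Z_0$ is a component of $Z$ with stabilizer $H_0$. Then $\bltwo(H_0,Z_0)\leq\bltwo(H,Z')$.
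\item\label{c:inject} Let $\Gamma$ be an $H$-graph with finite edge stabilizers, let $K\leq H$, and let $\Delta\to\Gamma$ be a combinatorial $K$-map of graphs that is injective on edges. Then $\Hone(\Delta)\to\Hltwo(K,\Delta)$ and $\Hltwo(K,\Delta)\to\Hltwo(H,\Gamma)$ are injective.
\end{enumerate}
\end{lem}
\begin{proof}
In~\eqref{c:surj}, the algebraic mapping cone is exact in degrees $0$ and $1$. This persists after tensoring with $\cN H$, because the tensor product is right exact. Statement~\eqref{c:collapse} follows from the Mayer--Vietoris sequence, since collapsing the components of $A$ induces an isomorphism on homology in degree zero. In~\eqref{c:glue}, the two complexes have the same chains in degrees $1$ and $2$, so $\Hltwo(H,Z)$ embeds in $\Hltwo(H,Z')$. In~\eqref{c:inject}, all three modules embed compatibly in the space of square-summable functions on the edges of $\Gamma$.
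\end{proof}

\begin{lem}[Graphs without $\ell^2$-Cycles]\label{lem:nocycles}
Let $\Delta$ be a connected cocompact $K$-graph with finite edge stabilizers and $\bltwo(K,\Delta)=0$. Then $\Delta$ is a tree, and $K$ is elliptic or virtually cyclic.
\end{lem}
\begin{proof}
The module $\Hltwo(K,\Delta)$ lies in a finitely generated projective module, so it vanishes. By Lemma~\ref{lem:compare}\eqref{c:inject}, $\Delta$ is a tree. Suppose $K$ is not elliptic. Then $K$ is infinite, and we may replace $\Delta$ by a minimal invariant subtree, in which all vertices have valence at least two. In~\eqref{eq:euler}, give half of the term of each edge to each of its endpoints. A vertex $y$ of valence $d$ with finite stabilizer then contributes $(d/2-1)|K_y|^{-1}$, and a vertex with infinite stabilizer contributes a positive amount. The total is zero, so $\Delta$ is a line with finite stabilizers.
\end{proof}

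\section{Junction Complexes}\label{sec:junction}

From now on $G$ has a fixed peripheral structure with constant $M$, and $H$ is a subgroup of $G$.

\begin{defn}[Junction Graph]
A \emph{junction graph} for $H$ is a connected cocompact $H$-graph with an invariant orientation such that:
\begin{enumerate}
\item[(J1)] edges have finite stabilizers, and sinks have elementary stabilizers,
\item[(J2)] each vertex has at most two outgoing edges, and
\item[(J3)] there is no infinite directed path.
\end{enumerate}
Here a \emph{sink} is a vertex with no outgoing edge.
\end{defn}

By (J2), the edges leaving a non-sink $y$ have the same stabilizer, which has index at most two in $H_y$. So non-sinks have finite stabilizers. By (J3), a directed path meets each orbit of vertices at most once. The \emph{height} of $y$ is the greatest length of a directed path starting at $y$.

\begin{rem}
One should picture a sink as a point or a line, and a non-sink as a segment that ends perpendicularly on the objects to which it points. An edge records one such junction. A closed path of length $k$ is then a polygon with $k$ right angles. This picture is made precise in Section~\ref{sec:gb}.
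\end{rem}

\begin{defn}[Junction Complex]
A \emph{junction complex} for $H$ is a cocompact $H$-complex $Y$ such that $Y^{(1)}$ is a junction graph, $H$ acts freely on the set of $2$-cells, and $\Hone(Y)=0$. We say that $Y$ is
\begin{itemize}
\item \emph{folded} if $Y^{(1)}$ has girth at least five and each $2$-cell has boundary length at least five,
\item \emph{tight} if it is folded and no vertex has a disconnected link, and
\item \emph{full} if each elementary subgroup of $H$ is virtually cyclic or fixes a vertex of $Y$.
\end{itemize}
Let $Y^\square$ be the union of $Y^{(1)}$ and the $2$-cells of boundary length at most four.
\end{defn}

Fullness is needed only for Theorem~\ref{thm:relhyp}.

\begin{defn}[Complexity]
The \emph{degree} of an edge of $Y$ is the number of times that it is traversed by attaching paths of $2$-cells. It is finite by (J1). With $w$ running over the orbits of $2$-cells, define
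\[ \area(Y)=\sum_w \max\{2|\partial w|-9,\,0\}, \qquad \rank(Y)=\bltwo(H,Y^{(1)}).\]
Let $\degr(Y)$ be the sum over $w$ of the degrees of the $|\partial w|$ edges along the attaching path of $w$. The \emph{complexity} of $Y$ is the triple $\bigl(\area(Y),\rank(Y),\degr(Y)\bigr)$, ordered lexicographically.
\end{defn}

A polygon with $k\geq5$ right angles has hyperbolic area proportional to $k-4$. We use $2(k-4)-1$, so that cutting it into two polygons of positive area counts as progress.

\begin{lem}[Tight Complexes]\label{lem:tight}
Let $Y$ be a tight junction complex for a non-elementary group. Then $Y$ has an edge, and every edge lies on a $2$-cell. Any two $2$-cells are joined by a chain of $2$-cells in which consecutive terms share an edge. There are at most $5\area(Y)$ orbits of edges, and likewise of vertices.
\end{lem}
\begin{proof}
The complex is not a single vertex or a single edge, since the group is not elementary. An edge on no $2$-cell gives an isolated vertex in the link of each of its endpoints, and would therefore be all of $Y$. Chains exist because $Y$ and its links are connected. The last statement holds since $k\leq 5(2k-9)$ for $k\geq5$.
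\end{proof}

\begin{lem}[Well-Ordering]\label{lem:wellorder}
Fix $a$ and $B$. Consider tight junction complexes for non-elementary subgroups that have area $a$ and edge stabilizers of order at most $B$. Their complexities form a well-ordered set.
\end{lem}
\begin{proof}
It suffices to exclude a strictly decreasing sequence of ranks. We use~\eqref{eq:euler}, where $|H|^{-1}=0$. By Lemma~\ref{lem:tight}, the sum over edges takes finitely many values, and the sum over vertices consists of at most $5a$ terms from $\{0,1,\frac12,\frac13,\dots\}$. Pass to a subsequence along which the first sum is constant and each term of the second is non-increasing. Along it the rank is non-decreasing.
\end{proof}

\section{Equivariant Folding}\label{sec:folding}

\subsection{Removing short cycles}

\begin{lem}[Collapsing Large Edges]\label{lem:large}
Let $\Gamma$ be a connected cocompact oriented $H$-graph that satisfies (J2) and (J3), and whose sinks have elementary stabilizers. Let $O$ be an orbit of non-sinks whose outgoing edges end at sinks and have stabilizers of order greater than $M$. Suppose all other edges have finite stabilizers. Collapsing each component of the union of the edges leaving $O$ gives a junction graph with fewer orbits of non-sinks.
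\end{lem}
\begin{proof}
Each component becomes a sink, and we must show that its stabilizer is elementary. For each sink $p$ in the component, $H_p$ lies in a unique member $P(p)$ of $\cP$. If a vertex of $O$ points to $p$ and $q$, then $|H_p\cap H_q|>M$, so $P(p)=P(q)$. Thus $P(p)$ is the same for all $p$. The stabilizer of the component normalizes this member and hence lies in it.
\end{proof}

\begin{lem}[Equivariant Folding]\label{lem:fold}
For each junction graph $\Gamma$ there are a junction graph $\bar\Gamma$ of girth at least five and a $\pi_1$-surjective $H$-map $\Gamma\to\bar\Gamma$ that sends each edge to an edge or a vertex.
\end{lem}
\begin{proof}
We induct on the number $m$ of orbits of non-sinks. List these orbits as $O_1,\dots,O_m$ in order of height. Let $\Gamma_i$ consist of the sinks, the vertices in $O_1\cup\dots\cup O_i$, and their outgoing edges. The graph $\Gamma_0$ has no edges. Suppose $\Gamma_{i-1}$ has girth at least five. Let $y\in O_i$ point to $p$ and $q$, where $p=q$ if $y$ has only one outgoing edge. Both $p$ and $q$ lie in $\Gamma_{i-1}$.

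Suppose first that $p$ and $q$ are at distance at most two in $\Gamma_{i-1}$. The geodesic $\gamma$ between them is unique, so $H_y$ preserves it. Hence $H_y$ fixes a vertex $t$ of $\gamma$ within distance one of both $p$ and $q$. Indeed, take the midpoint if $|\gamma|=2$, and take $p$ otherwise, as there are no inversions. Delete $y$ and its outgoing edges, and reattach its incoming edges to $t$. Do this equivariantly. The result is a junction graph. Map $y$ to $t$, and map the outgoing edges of $y$ into $\gamma$. This map is $\pi_1$-surjective, because $y$ and $t$ are joined by a path whose image is null-homotopic. There are now fewer orbits of non-sinks, and induction applies.

Suppose next that the distance is at least three. Identify the vertices of $O_i$ that point to the same pair $\{p,q\}$, and identify their outgoing edges accordingly. This is a fold. The edges leaving the image of $y$ have stabilizer $H_p\cap H_q$. If this group is infinite, then $p$ and $q$ are sinks, so Lemma~\ref{lem:large} and induction apply.

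If it is finite, then we again have a junction graph, and the new $\Gamma_i$ has girth at least five. To see this, note that a cycle of length at most four through $y$ in $\Gamma_i$ consists of the two edges leaving $y$ and a path of length at most two from $p$ to $q$. That path can neither lie in $\Gamma_{i-1}$ nor pass through another vertex of $O_i$. We continue with $O_{i+1}$. After $O_m$, the whole graph has girth at least five.
\end{proof}

\begin{cor}[Folded Complexes]\label{cor:fold}
If $Y$ is a junction complex for $H$, then $H$ has a folded junction complex $\bar Y$ with
\[ \area(\bar Y)\leq\area(Y) \quad\text{and}\quad \rank(\bar Y)\leq\bltwo(H,Y^\square).\]
If $Y$ is full then so is $\bar Y$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:fold} to $Y^{(1)}$, and attach the $2$-cells along the images of their attaching paths. Lengths do not increase. Discard the cells whose new length is at most four, since their attaching paths are null-homotopic in $\bar\Gamma$. The resulting complex has $\Hone=0$ by $\pi_1$-surjectivity. The map $Y^{(1)}\to\bar\Gamma$ extends equivariantly over $Y^\square$, so Lemma~\ref{lem:compare}\eqref{c:surj} bounds the rank.
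\end{proof}

\subsection{Splitting at vertices}

\begin{lem}[Cut Vertices]\label{lem:cutvertex}
Let $Y$ be a folded junction complex for $H$. Then $H$ acts cocompactly on a tree with elementary edge stabilizers, so that each vertex stabilizer is elementary or has a tight junction complex of complexity at most that of $Y$. If $Y$ is full, then the action is admissible and these complexes are full.
\end{lem}
\begin{proof}
Form $Y^\circ$ by replacing each vertex of $Y$ with one copy for each component of its link. Let $B$ be the bipartite graph whose vertices are the vertices of $Y$ and the components of $Y^\circ$, with one edge for each vertex of $Y^\circ$. Up to homotopy, $Y$ is a graph of spaces over $B$ whose edge spaces are points. Since $\Hone(Y)=0$, the graph $B$ is a tree and each component of $Y^\circ$ has $\Hone=0$.

Each component is thus a tight junction complex for its stabilizer. Its area and degree are at most those of $Y$, and so is its rank by Lemma~\ref{lem:compare}\eqref{c:glue}. All other stabilizers in $B$ fix vertices of $Y$, so they are elementary.

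A subgroup that fixes a vertex $y$ of $Y$ is elliptic in $B$. If it also stabilizes a component of $Y^\circ$, then it fixes the first edge of $B$ on the path from that component to $y$. That edge is a vertex of the component. This proves the last statement.
\end{proof}

\begin{lem}[Bounding Stabilizers]\label{lem:bound}
Let $Y$ be a tight junction complex of area $a$ for a non-elementary group $H$. If some edge stabilizer has order greater than $2^{5a}M$, then $H$ has a junction complex of smaller area, which is full if $Y$ is.
\end{lem}
\begin{proof}
Start at the initial vertex of that edge. As long as the current vertex points to a non-sink, move to that non-sink. Each move divides the order of the stabilizer of the outgoing edges by at most two. By Lemma~\ref{lem:tight} there are fewer than $5a$ moves. We reach a vertex to whose orbit Lemma~\ref{lem:large} applies. Every edge lies on a $2$-cell, so the collapse shortens some attaching path. Discard any $2$-cells whose attaching paths become constant.
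\end{proof}

\section{The Gauss--Bonnet Count}\label{sec:gb}

This section and the next prove the following theorem.

\begin{thm}[Reducing Complexity]\label{thm:reduce}
Let $Y$ be a tight junction complex for a non-elementary group $H$. Suppose $H$ acts admissibly on a tree $T$ with no fixed vertex. Then $H$ acts cocompactly on a tree $T'$ with elementary edge stabilizers, so that each vertex stabilizer has a folded junction complex of complexity smaller than that of $Y$. If $Y$ is full, then the action on $T'$ is admissible and these complexes are full.
\end{thm}

\subsection{The subtrees $S_y$ and the complex $X$}

Let $\Gamma=Y^{(1)}$. By induction on height, we equivariantly assign to each vertex $y$ of $\Gamma$ an $H_y$-invariant subtree $S_y\subseteq T$.

Let $y$ be a sink. If $H_y$ is elliptic, let $S_y$ be a fixed vertex. Otherwise $H_y$ is two-ended, and $S_y$ is its invariant line, on which it acts cocompactly with finite stabilizers.

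Let $y$ point to $p$ and $q$, possibly with $p=q$. If $S_p$ and $S_q$ are disjoint, let $S_y$ be the shortest segment between them. Otherwise let $S_y$ be a vertex of $S_p\cap S_q$ fixed by the finite group $H_y$.

In all cases, for each edge $\varepsilon$ of $\Gamma$ with endpoints $y$ and $p$,
\begin{equation}\label{eq:perp}
S_y\cap S_p \text{ consists of a single vertex, which we call } f(\varepsilon).
\end{equation}

Form a graph $\widetilde\Gamma$ from disjoint copies of the trees $S_y$ as follows. For each edge $\varepsilon$ as above, add an edge, also called $\varepsilon$, joining the copies of $f(\varepsilon)$ in $S_y$ and $S_p$.

Consider a $2$-cell of $Y$ whose attaching path visits $y_1,\varepsilon_1,y_2,\dots,y_k,\varepsilon_k$. Attach a disc to $\widetilde\Gamma$ along $\sigma_1\varepsilon_1\cdots\sigma_k\varepsilon_k$, where $\sigma_i$ is the geodesic in $S_{y_i}$ from $f(\varepsilon_{i-1})$ to $f(\varepsilon_i)$. We call the $\sigma_i$ the \emph{sides} of the disc and the $\varepsilon_i$ its \emph{corners}. A side may be a single point. Doing this for all $2$-cells gives a cocompact $H$-complex $X$. Collapsing the trees $S_y$ recovers $Y$, so $\Hone(X)=0$.

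\subsection{Tracks and the complexes $Y_u$}

There is an $H$-map $\widetilde\Gamma\to T$ that restricts to the inclusion on each $S_y$ and sends the edge $\varepsilon$ to $f(\varepsilon)$. Extend it over one disc in each orbit, so that the preimage of the midpoints of the edges of $T$ is a union of disjoint properly embedded \emph{arcs}. Then extend equivariantly, using the free action on discs.

A \emph{track} is a component of the preimage in $X$ of the midpoint of an edge. It is a graph whose edges are arcs. Tracks are two-sided and $\Hone(X)=0$, so each track separates $X$. The graph $T'$ dual to the tracks is therefore a cocompact $H$-tree, and it maps equivariantly to $T$. Hence edge stabilizers of $T'$ are elementary, and $H$ fixes no vertex of $T'$.

The arcs cut each disc into \emph{pieces}. The corners of a piece are the corners of the disc that it contains, together with the endpoints of the arcs on its boundary. A piece with four corners is a \emph{rectangle}.

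\begin{lem}[Gauss--Bonnet]\label{lem:gb}
No arc joins a side to itself or to an adjacent side. If a disc with $k$ corners is cut into pieces with $k_1,\dots,k_n$ corners, then
\[ k_j\geq4 \text{ for all } j, \qquad\text{and}\qquad \sum_{j=1}^n(k_j-4)=k-4.\]
\end{lem}
\begin{proof}
The endpoints of an arc lie over the same edge of $T$. A side is a geodesic, so it crosses this edge at most once. By~\eqref{eq:perp}, adjacent sides cross no common edge. This proves the first statement.

A piece bounded by exactly one arc therefore contains at least two corners of the disc, so it has at least four corners. The same bound is clear for all other pieces. Each arc adds one piece and four corners, which gives the formula.
\end{proof}

For a vertex $u$ of $T'$, let $X_u$ be the closure of the corresponding component of the complement of the tracks. Let $Y_u$ be obtained from $X_u$ by collapsing each track in it to a vertex.

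Let $v\in T$ be the image of $u$. The other vertices of $Y_u$ are copies $(y,v)$ of $v$ in some of the trees $S_y$. The edges of $Y_u$ are edges $\varepsilon$ with $f(\varepsilon)=v$, together with half-edges of the $S_y$ that run from $(y,v)$ to a track. Orient the former as in $\Gamma$, and orient the latter towards the track. A piece with $k_j$ corners becomes a $2$-cell of boundary length $k_j$.

\begin{lem}[Area Does Not Increase]\label{lem:area}
The complex $Y_u$ is a junction complex for $H_u$, and $\area(Y_u)\leq\area(Y)$. If equality holds, then each disc has exactly one piece that is not a rectangle, and this piece lies in a translate of $X_u$. If $Y$ is full, then the action on $T'$ is admissible and $Y_u$ is full.
\end{lem}
\begin{proof}
Collapsing all the tracks of $X$ gives a complex with $\Hone=0$. It consists of the complexes $Y_u$ joined at points in the pattern of $T'$. So $\Hone(Y_u)=0$.

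The tracks are sinks of $Y_u$ with elementary stabilizers. If $y$ is a sink of $Y$, then $(y,v)$ has no outgoing edge when $S_y$ is a point, and has two when $S_y$ is a line. If $y$ is a non-sink and $S_y$ is a point, then $(y,v)$ keeps the outgoing edges of $y$. If $S_y$ is a nondegenerate segment, then $(y,v)$ has two outgoing half-edges when $v$ is interior to $S_y$. When $v$ is an endpoint, it has one half-edge and one of the outgoing edges of $y$. This proves (J2). Condition (J3) is inherited from $\Gamma$. Condition (J1) holds because $H_y$ acts on $S_y$ with finite edge stabilizers.

Suppose a disc with $k$ corners has $n'$ pieces that are not rectangles. By Lemma~\ref{lem:gb}, we have $n'\geq1$, and these pieces contribute $2(k-4)-n'$ in total to the area. The disc itself contributes $2(k-4)-1$. This gives the inequality and its case of equality.

Suppose $Y$ is full, and let $E\leq H$ be elementary and not virtually cyclic. Then $E$ fixes a sink $y$, and $S_y$ is a point. So $E$ fixes the vertex $u'$ of $T'$ for which $S_y\subseteq X_{u'}$. If also $E\leq H_u$, then either $u'=u$ or $E$ fixes the first edge from $u$ to $u'$. Thus
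\begin{equation}\label{eq:anchor}
E \text{ fixes a vertex of } \widetilde\Gamma \text{ in } X_u, \text{ or stabilizes a track in } X_u.
\end{equation}
In both cases $E$ fixes a vertex of $Y_u$.
\end{proof}

\section{Splittings that Preserve Area}\label{sec:preserve}

We keep the notation of Section~\ref{sec:gb}, and fix a vertex $u$ of $T'$ with $\area(Y_u)=\area(Y)$. The unique piece of a disc that is not a rectangle is its \emph{core}. The \emph{center} of the corresponding $2$-cell of $Y$ is the vertex $u'$ of $T'$ for which $X_{u'}$ contains the core. All centers lie in the orbit of $u$.

\subsection{Pushing tracks to the $1$-skeleton}

Let $\alpha$ be an arc. The part of its disc that $\alpha$ separates from the core is a union of rectangles. By the count in Lemma~\ref{lem:gb}, this part contains exactly two corners $\varepsilon,\varepsilon'$ of the disc, and all arcs in it are parallel to $\alpha$. Each rectangle thus has a \emph{front}, namely the arc on its boundary that faces the core.

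Let $W$ be $X$ with the interiors of the cores removed. Collapsing the rectangles from their fronts is an equivariant deformation retraction of $W$ onto $\widetilde\Gamma$. Composing with $\widetilde\Gamma\to\Gamma$ gives an $H$-map
\[ \pi\colon W\to\Gamma, \]
which sends $\alpha$ to the path formed by $\varepsilon$ and $\varepsilon'$. Subdivide each arc into two \emph{half-arcs}, so that $\pi$ sends each half-arc to an edge.

\begin{defn}[The Graph $\tau^*$]
For a track $\tau$, let $\tau^*$ be obtained from $\tau$ by identifying half-arcs that have the same image under $\pi$.
\end{defn}

Suppose $\tau$ lies over the edge $e$ of $T$. A half-arc of $\tau$ with image $\varepsilon$ issues from the midpoint of $e$ in $S_y$, where $y$ is an endpoint of $\varepsilon$. By~\eqref{eq:perp}, only one endpoint $y$ of $\varepsilon$ has $e\subseteq S_y$. So $\tau\to\tau^*$ is a fold. The induced map $\tau^*\to\Gamma$ is injective on edges.

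\begin{lem}[Rank Does Not Increase]\label{lem:rank}
We have $\bltwo(H_u,Y_u^\square)\leq\rank(Y)$. The inequality is strict if $\bltwo(H_\tau,\tau^*)>0$ for some track $\tau$.
\end{lem}
\begin{proof}
Each $S_y$ is a point, a segment with finite $H_y$, or a line with two-ended $H_y$. By~\eqref{eq:euler}, $\bltwo(H_y,S_y)=0$. Lemma~\ref{lem:compare}\eqref{c:collapse} then gives
\[ \bltwo(H,W)=\bltwo(H,\widetilde\Gamma)=\rank(Y).\]

Let $\bar W$ be $W$ with each track collapsed to a point. It is obtained from the disjoint union of the complexes $Y_{u'}^\square$ by identifying vertices. Let $I\subseteq\Hltwo(H,\Gamma)$ be the image under $\pi$ of $\Hltwo$ of the union of the tracks. By Lemma~\ref{lem:compare}\eqref{c:glue} and~\eqref{c:collapse},
\[ \bltwo(H_u,Y_u^\square)\leq\bltwo(H,\bar W)\leq\rank(Y)-\dim_{\cN H} I.\]

By Lemma~\ref{lem:compare}\eqref{c:surj} and~\eqref{c:inject}, the first of the maps
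\[ \Hltwo(H_\tau,\tau)\longrightarrow\Hltwo(H_\tau,\tau^*)\longrightarrow\Hltwo(H,\Gamma)\]
is surjective and the second is injective. So if $\bltwo(H_\tau,\tau^*)>0$ then $I\neq0$. As $I$ lies in the finitely generated projective module $\cN H\otimes_{\C H} C_1(\Gamma;\C)$, it has positive dimension.
\end{proof}

\subsection{The immersion $Z\to Y$}

In this subsection we assume that $\bltwo(H_\tau,\tau^*)=0$ for every track $\tau$. By Lemma~\ref{lem:nocycles}, each $\tau^*$ is a tree. We will not collapse the tracks. Instead, we construct an $H_u$-complex $Z$ from $X_u$ in three steps.
\begin{enumerate}
\item The front of a rectangle in $X_u$ lies on no other piece of $X_u$. Collapse each such rectangle from its front. The remaining arcs are those whose core lies on the same side as $X_u$ within their disc.
\item Collapse each half-edge of each $S_y$ in $X_u$ to its vertex $(y,v)$. The edges that remain are half-arcs and edges $\varepsilon$, and $\pi$ sends each of them to an edge of $\Gamma$.
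\item Identify edges that have the same image in $\Gamma$.
\end{enumerate}

The third step is a fold. Indeed, an edge $\varepsilon$ of $\widetilde\Gamma$ can lie in $X_u$ only if $f(\varepsilon)=v$. A remaining half-arc with image $\varepsilon$ issues from a vertex $(y,v)$, where $y$ is an endpoint of $\varepsilon$. The side of the disc in $S_y$ leads from $v$, across the track, to $f(\varepsilon)$. It is a geodesic, so $f(\varepsilon)\neq v$. By~\eqref{eq:perp}, $y$ is then the only endpoint of $\varepsilon$ with $v\in S_y$. Hence all half-arcs with image $\varepsilon$ issue from the same vertex, and none is identified with an edge of $\widetilde\Gamma$.

We obtain an $H_u$-map $\varphi\colon X_u\to Z$. Both $\varphi$ and its restriction $W\cap X_u\to Z^{(1)}$ are $\pi_1$-surjective. We also obtain a combinatorial $H_u$-map $Z\to Y$ that is injective on edges. The $2$-cells of $Z$ are the cores in $X_u$, and they correspond bijectively to the $2$-cells of $Y$ with center $u$.

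Each arc $\alpha$ in $X_u$, including each front, is sent by $\varphi$ to a path of length two lying over $\pi(\alpha)$. Since $Z\to Y$ is injective on edges,
\begin{equation}\label{eq:factor}
\text{the restriction of } \varphi \text{ to a track } \tau\subseteq X_u \text{ factors through } \tau^*.
\end{equation}

\begin{lem}[$Z$ is a Junction Complex]\label{lem:Zjunction}
With the orientation pulled back from $Y$, the complex $Z$ is a folded junction complex for $H_u$. If $Y$ is full then so is $Z$.
\end{lem}
\begin{proof}
The complex $Z$ is connected and cocompact, since $X_u$ is. Conditions (J1)--(J3) and the bounds on girth and boundary length are inherited from $Y$, because $Z\to Y$ is equivariant and injective on edges.

As $\Hone(Y_u)=0$, the space $\Hone(X_u)$ is spanned by cycles in tracks. These die in $Z$ by~\eqref{eq:factor}, since each $\tau^*$ is a tree. As $\varphi$ is $\pi_1$-surjective, $\Hone(Z)=0$.

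Suppose $Y$ is full, and let $E\leq H_u$ be elementary and not virtually cyclic. By~\eqref{eq:anchor}, we may assume that $E\leq H_\tau$ for a track $\tau\subseteq X_u$. Then $H_\tau$ is not virtually cyclic, so it fixes a vertex of $\tau^*$ by Lemma~\ref{lem:nocycles}. By~\eqref{eq:factor}, $E$ fixes a vertex of $Z$.
\end{proof}

\begin{lem}[Degree Decreases]\label{lem:degree}
We have $\area(Z)=\area(Y)$, $\rank(Z)\leq\rank(Y)$, and $\degr(Z)<\degr(Y)$.
\end{lem}
\begin{proof}
All centers lie in the orbit of $u$. So the $H_u$-orbits of $2$-cells of $Z$ correspond bijectively to the $H$-orbits of $2$-cells of $Y$, and the areas agree.

The map $\Hltwo(H_u,W\cap X_u)\to\Hltwo(H_u,Z^{(1)})$ is surjective by Lemma~\ref{lem:compare}\eqref{c:surj}. Let $J$ be the submodule of its domain that comes from the tracks. By~\eqref{eq:factor} and our assumption on the graphs $\tau^*$, the image of $J$ has dimension zero. By Lemma~\ref{lem:compare}\eqref{c:collapse}, the quotient of the domain by $J$ is $\Hltwo(H_u,Y_u^\square)$. With Lemma~\ref{lem:rank} this gives
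\[ \rank(Z)\leq\bltwo(H_u,Y_u^\square)\leq\rank(Y).\]

The degree of an edge of $Z$ is the number of times that its image in $Y$ is traversed by $2$-cells with center $u$. Hence $\degr(Z)\leq\degr(Y)$. If equality holds, then every $2$-cell of $Y$ that shares an edge with a $2$-cell of center $u$ also has center $u$. By Lemma~\ref{lem:tight}, all $2$-cells then have center $u$. So $H$ fixes $u$, which is impossible.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:reduce}}

Let $u$ now be any vertex of $T'$. If $\area(Y_u)<\area(Y)$, then Corollary~\ref{cor:fold} applied to $Y_u$ gives a folded complex of smaller area.

Otherwise the areas are equal, by Lemma~\ref{lem:area}. If some track has $\bltwo(H_\tau,\tau^*)>0$, then Lemma~\ref{lem:rank} and Corollary~\ref{cor:fold} give a folded complex of no larger area and smaller rank. If no track does, then $Z$ is a folded complex of smaller complexity, by Lemmas~\ref{lem:Zjunction} and~\ref{lem:degree}.

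The statements about fullness follow from Lemmas~\ref{lem:area} and~\ref{lem:Zjunction} and Corollary~\ref{cor:fold}. \qed

\section{Existence of Hierarchies}\label{sec:hierarchies}

\begin{thm}[Finite Hierarchies]\label{thm:general}
Let $G$ have a peripheral structure, and let $H\leq G$ have a junction complex $Y$. Then $H$ has a finite hierarchy over elementary subgroups in which each terminal group is elementary or fixes a vertex in every admissible action. If $Y$ is full, then all actions in the hierarchy can be taken to be admissible.
\end{thm}
\begin{proof}
Call $(H,Y)$ a \emph{counterexample} if $Y$ is a junction complex for $H$ and $H$ has no such hierarchy. For the second statement, use only full complexes and admissible actions throughout. Each result quoted below respects this restriction.

A group in a counterexample is not elementary. If it acts cocompactly on a tree with elementary edge stabilizers, then some vertex stabilizer also has no such hierarchy, since there are finitely many orbits of vertices.

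Suppose a counterexample exists, and let $a$ be the least area of one. By Corollary~\ref{cor:fold} and Lemma~\ref{lem:cutvertex}, there is a tight counterexample of area $a$. By Lemma~\ref{lem:bound}, every tight counterexample of area $a$ has edge stabilizers of order at most $2^{5a}M$. By Lemma~\ref{lem:wellorder}, there is a tight counterexample $(H,Y)$ of least complexity.

The group $H$ cannot serve as a terminal group, so it has an admissible action with no fixed vertex. Theorem~\ref{thm:reduce} gives a folded counterexample of smaller complexity, and Lemma~\ref{lem:cutvertex} then gives a tight one. This contradicts the choice of $(H,Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the Cayley complex of a finite presentation of $G$. Subdivide each edge at its midpoint, and orient both halves away from the midpoint. This is a junction complex for $G$, with respect to the peripheral structure given by the maximal infinite members of $\cC$. Apply Theorem~\ref{thm:general}. By Lemma~\ref{lem:cylinders}, a terminal group that is not in $\cC$ does not split over $\cC$.
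\end{proof}

\begin{rem}
The proof uses only that $\Hone$ of the initial complex vanishes. So Theorem~\ref{thm:main} also holds for groups of type $FP_2$ over $\mathbb Q$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:relhyp}]
Let $G$ be hyperbolic relative to $P_1,\dots,P_k$. We use two standard facts. First, infinite maximal elementary subgroups are their own normalizers, and there is a constant $M$ with the following properties: every elementary subgroup of order greater than $M$ lies in a unique maximal elementary subgroup, and every finite subgroup of order greater than $M$ is parabolic~\cite[\S3]{GL15}. So the infinite maximal elementary subgroups form a peripheral structure, and the two meanings of ``elementary'' agree.

Second, $G$ is the quotient of $F*P_1*\dots*P_k$ by the normal closure $K$ of finitely many elements, where $F$ is a finitely generated free group~\cite{Os06}. Write this free product as a graph of groups with trivial edge groups, whose vertex groups are the trivial group and the $P_i$. Since each $P_i$ embeds in $G$, the group $K$ acts freely on the Bass--Serre tree. The quotient is a connected cocompact $G$-graph with trivial edge stabilizers. Its vertex stabilizers are trivial or are conjugates of the $P_i$.

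Attach one free orbit of $2$-cells for each normal generator of $K$. Then subdivide and orient the edges as in the previous proof. The result is a simply connected junction complex for $G$. It is full, since every parabolic subgroup fixes a vertex. Theorem~\ref{thm:general} now gives the hierarchy.
\end{proof}

\end{document}
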